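\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\logeps}{|\!\log\eps|}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Vortex dynamics and sound for the two dimensional Gross-Pitaevskii equation in a compressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We obtain the law of motion of quantized vortices in the semiclassical limit of the Gross-Pitaevskii equation, in a smooth time dependent potential flow of arbitrary Mach number. The law couples the vortices to the sound that they emit, and its error is small compared with the size of a core. The main new estimate controls the time average of the stress in the cores linearly by the excess of energy.
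\end{abstract}

\section{Introduction}

This paper concerns the limit $\eps\to0$ in the Gross-Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
\ii\eps\,\partial_t\psi+\frac{\eps^2}{2}\Delta\psi=\big(V(x,t)+|\psi|^2\big)\psi
\end{equation}
for $\psi:\T^2\times[0,T]\to\C$, where $\T^2=\R^2/\mathbb Z^2$ and $V$ is smooth and real. We work with smooth initial data, for which the solution stays smooth by the argument of \cite{BG}. Equation \eqref{GP} describes a superfluid in units where the speed of sound is of order one, while the quantum of circulation and the size of a vortex core are of order $\eps$.

Solutions without vortices behave like $\sqrt\rho\,e^{\ii S/\eps}$, where
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho U)=0,\qquad \partial_tS+\tfrac12|U|^2+V+\rho=0,\qquad U=\nabla S .
\end{equation}
These are the compressible Euler equations for a potential flow. We fix a smooth solution of \eqref{euler} on $\T^2\times[0,T]$ with $\rho>0$. No smallness is assumed, and the flow may be supersonic. Our purpose is to determine how vortices placed in this flow move, and which sound they produce.

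Given a solution $\psi_\eps$ of \eqref{GP}, write $\psi_\eps=\sqrt\rho\,e^{\ii S/\eps}w_\eps$ and set
\[
\sigma_\eps:=\frac{|\psi_\eps|^2-\rho}{\eps},\qquad
j_\eps:=(\ii w_\eps,\nabla w_\eps),\qquad
J_\eps:=\tfrac12\curl j_\eps,\qquad
e_\eps:=\frac\rho2|\nabla w_\eps|^2+\frac12\sigma_\eps^2 ,
\]
where $(z,z'):=\operatorname{Re}(z\bar z')$. The fluid has density $\rho+\eps\sigma_\eps$ and velocity $U+\eps j_\eps/|w_\eps|^2$, and the Jacobian $J_\eps$ detects its vortices.

We now describe the limiting objects. Let $a_1^0,\dots,a_N^0\in\T^2$ be distinct and let $d_1,\dots,d_N\in\{\pm1\}$ have sum zero. Denote by $a_i(t)$ the trajectory of $U$ issued from $a_i^0$, and put $y_i:=x-a_i(t)$ and $\rho_i(t):=\rho(a_i(t),t)$. Fix $r_0>0$ such that the discs $B(a_i(t),4r_0)$ are embedded and disjoint for all $t$. Let $\chi$ be a smooth radial cut-off, equal to $1$ on $B_1$ and supported in $B_2$, and define
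\[
\chi_r:=\chi(\cdot/r),\qquad K:=\sum_{i=1}^N d_i\,\chi_{r_0}(y_i)\frac{y_i^\perp}{|y_i|^2},\qquad (x_1,x_2)^\perp:=(-x_2,x_1).
\]
We fix a function $\sigma^0$ and a vector field $v^0$ such that
\begin{equation}\label{admissible}
\sigma^0,\ v^0-K(\cdot,0)\in H^{3/4}(\T^2),\qquad \curl v^0=2\pi\sum_i d_i\delta_{a_i^0}.
\end{equation}
The \emph{acoustic field} $(\sigma,v)$ is the solution, with these data, of the linearized Euler equations
\begin{equation}\label{AC}\tag{AC}
\partial_t\sigma+\dv(\sigma U+\rho v)=0,\qquad
\partial_tv+U\cdot\nabla v+v\cdot\nabla U+\nabla\sigma=0 .
\end{equation}
It has point vortices at the $a_i(t)$ and is of class $H^{3/4}$ elsewhere (see Section \ref{sec:acoustic}). Its energy density is $e_*:=\frac\rho2|v|^2+\frac12\sigma^2$.

Let $\gamma$ be the core energy constant of Bethuel, Brezis and H\'elein, recalled in Section \ref{sec:known}. We introduce the local healing length, the \emph{core radius}, and the exterior of the cores:
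\[
\ell_i(t):=\frac{\eps}{\sqrt{2\rho_i(t)}},\qquad
\lambda_i(t):=e^{-\gamma/\pi}\ell_i(t),\qquad
\Omega_\eps(t):=\T^2\setminus\bigcup_i B(a_i(t),\lambda_i(t)).
\]
The law of motion is the ordinary differential equation
\begin{equation}\label{law}
\dot\xi_i^\eps=U(\xi_i^\eps,t)+\eps\,\bar v_i^\eps(t),\qquad
\bar v_i^\eps(t):=\frac1{2\pi\lambda_i(t)}\int_{\partial B(a_i(t),\lambda_i(t))}v(\cdot,t),
\end{equation}
with $\xi_i^\eps(0)=a_i^0$. In words, a vortex moves with the ambient velocity plus the mean of the acoustic velocity over the rim of its core.

\begin{thm}\label{thm:law}
Let $\psi_\eps$ be smooth solutions of \eqref{GP} whose initial data satisfy
\begin{gather}
(\sigma_\eps,j_\eps)(0)\to(\sigma^0,v^0)\ \text{ in }H^{-5}(\T^2),\qquad
\Big\|J_\eps(0)-\pi\sum_i d_i\delta_{a_i^0}\Big\|_{W^{-1,1}(\T^2)}\le\eps^{4/5},\label{H1}\\
\int_{\T^2}e_\eps(0)\le\int_{\Omega_\eps(0)}e_*(0)+o(1).\label{H2}
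\end{gather}
If the expansion
\begin{equation}\label{expansion}
J_\eps(t)=\pi\sum_{i=1}^N d_i\,\delta_{\xi_i^\eps(t)}+\frac\eps2\curl\Big(\frac{\sigma v}{\rho}\Big)(t)+o(\eps)
\qquad\text{in }\mathcal D'(\T^2)
\end{equation}
holds at $t=0$, then it holds uniformly for $t\in[0,T]$. Moreover, uniformly in $t$,
\begin{equation}\label{xiexp}
\xi_i^\eps(t)=a_i(t)+\eps\logeps\,b_i(t)+\eps\,c_i(t)+o(\eps),
\end{equation}
where $c_i$ is a continuous function independent of $\eps$, and
\[
\dot b_i=DU(a_i,t)\,b_i-\frac{d_i}{2}\nabla^\perp\log\rho(a_i,t),\qquad b_i(0)=0 .
\]
\end{thm}

The norm in \eqref{H1} is dual to $\max(\|\zeta\|_\infty,\|\nabla\zeta\|_\infty)$. Data satisfying all the hypotheses are constructed in Section \ref{sec:data}, for arbitrary positions, degrees of sum zero and initial sound.

\begin{rem}{\rm
The first term in \eqref{xiexp} is Helmholtz's law. The second is a drift across the density gradient. The third contains the interaction between vortices, the effect of incoming sound, and the reaction of each vortex to its own radiation. It depends on the whole past of the flow, through \eqref{AC}. The error is smaller than the core, and at this precision the position of a vortex is understood as a first moment of the Jacobian. We do not claim the same precision for the zeros of $\psi_\eps$.}
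\end{rem}

The passage from \eqref{GP} to \eqref{euler} was justified in \cite{Gr,LZ,AC}, among others. These results describe the fluid on the macroscopic scale, where a vortex of size $\eps$ is invisible. Amplitudes with zeros are allowed in \cite{LS}, but their cores have size of order one. The linear acoustic regime was studied in \cite{BDS}, in the absence of vortices.

Rigorous laws of motion, on the other hand, have been obtained at small Mach number. For a uniform background the vortices obey Kirchhoff's law \cite{CJ,LX,BJS,JSp2}. For a stationary background at rest, Jerrard and Smets \cite{JS} proved the drift along the level lines of the density, and Kurzke, Marzuola and Spirn \cite{KMS} combined the two effects for weak inhomogeneities. Sound disappears from all these limits. The closest result that involves sound is due to del Pino, Juneman and Musso \cite{dPJM}. In a uniform background at rest, they construct particular solutions for which a wave equation gives a small correction to Kirchhoff's law.

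In the physics literature, vortices in a compressible superfluid have been treated since Popov \cite{Po} as charges coupled to a wave field; see \cite{AF}, and \cite{SdC} for time dependent backgrounds. A formal law in a non uniform condensate was derived in \cite{RP}. The paper \cite{GPHS} gives an exact local formula for the velocity of a zero in terms of the unknown solution, and reviews the competing closed approximations. To our knowledge, Theorem \ref{thm:law} is the first derivation of a closed law in a compressible ambient flow. It applies to all well prepared data and retains sound at the same order as the interaction between vortices. It is confined to the acoustic time scale, so it does not contain the results at small Mach number quoted above, which hold on longer intervals.

\subsection{The excess of energy and Theorem \ref{thm:energy}}

Theorem \ref{thm:law} rests on a stability estimate for the excess
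\[
\Sigma_\eps(t):=\int_{\T^2}e_\eps(t)-\int_{\Omega_\eps(t)}e_*(t).
\]
Each of the two integrals is of order $\logeps$, and neither is conserved, because the ambient flow exchanges energy with the vortices. To measure the distance between the two fields we set $O_\eps(t):=\T^2\setminus\bigcup_iB(a_i(t),\sqrt\eps)$ and
\[
\cD_\eps(t):=\int_{O_\eps(t)}\frac\rho2\big|\nabla|w_\eps|\big|^2+\frac\rho2\Big|\frac{j_\eps}{|w_\eps|}-v\Big|^2+\frac12(\sigma_\eps-\sigma)^2 ,
\]
with $j_\eps/|w_\eps|:=0$ where $w_\eps=0$.

\begin{thm}\label{thm:energy}
There is a constant $C_0$, depending only on $\rho$ and $U$, with the following property. If \eqref{H1} holds and $\Sigma^0:=\limsup_{\eps\to0}\Sigma_\eps(0)<\infty$, then $\Sigma^0\ge0$ and, uniformly for $t\in[0,T]$,
\[
\cD_\eps(t)\le\Sigma_\eps(t)+o(1)\le e^{C_0t}\,\Sigma^0+o(1).
\]
\end{thm}

Under \eqref{H2} we have $\Sigma^0=0$. The sound in $\psi_\eps$ then converges to the solution of \eqref{AC} in the energy norm, up to distance $\sqrt\eps$ from the vortices.

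\subsection{Elements in the proofs}\label{sec:elements}

We use a modulated energy, as in \cite{LZ,Se}. For a field $A$ of symmetric matrices, define
\[
q_\eps[A]:=\frac\rho2\sum_{k,m}A_{km}(\partial_kw_\eps,\partial_mw_\eps)+\frac{\tr A}{4}\sigma_\eps^2,\qquad
q_*[A]:=\frac\rho2Av\cdot v+\frac{\tr A}{4}\sigma^2,
\]
and
\[
\cR_\eps[A](t):=\int_{\T^2}q_\eps[A]-\int_{\Omega_\eps(t)}q_*[A].
\]
Thus $q_\eps[I]=e_\eps$, $q_*[I]=e_*$ and $\cR_\eps[I]=\Sigma_\eps$. For a vector field $X$ and a function $\varphi$, we write
\[
A_X:=DX+DX^T,\qquad X_\varphi:=\nabla^\perp\varphi/\rho,\qquad D_t:=\partial_t+U\cdot\nabla .
\]
Up to negligible terms, solutions of \eqref{GP} satisfy
\begin{equation}\label{twoids}
\frac d{dt}\int e_\eps=-\int q_\eps[A_U],\qquad
\frac2\eps\frac d{dt}\int\varphi J_\eps=\frac2\eps\int (D_t\varphi)J_\eps-\int q_\eps[A_{X_\varphi}].
\end{equation}
The acoustic field obeys parallel identities on $\Omega_\eps(t)$, and \eqref{law} arises there as a boundary term. This is the cut-off method of classical vortex dynamics \cite{Sa}. Both theorems therefore reduce to an estimate of $\cR_\eps[A_X]$.

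If $A$ is a multiple of the identity at each vortex, then $\cR_\eps[A]$ is bounded by the excess (Proposition \ref{prop:core}). The proof uses the technique of \cite[Proposition 3]{JS}, in which the current is compared with a vortex field near the core by testing the Jacobian against a truncated logarithm.

The difficulty comes from the shear of $U$, for which no such bound is available at a fixed time. Indeed, a vortex with bounded excess may carry a traceless stress of order $\logeps^{1/2}$, see \cite{KS}. As in \cite{JSp2,JS} the remedy is to average in time, but we do so in a different way. We choose $\varphi$ quadratic at each vortex and supported at distance $O(R)$ from it, so that $X_\varphi$ has the same shear as $U$ there. The second identity in \eqref{twoids} then converts the shear term into integrals of $J_\eps/\eps$ against functions vanishing to second order at the vortices. We show that these integrals are $O(R)$, and we let $R\to0$ after $\eps\to0$ (Proposition \ref{prop:average}). A correction of the energy by a localized momentum also appears in the linear analysis of \cite{dPJM}.

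Throughout, constants may depend on the background, the acoustic field and the family of data, unless we say otherwise. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\eps$, uniformly over the times under consideration, when the test fields and the number $M$ below are fixed. Near a given vortex we often write $y,d,\lambda$ for $y_i,d_i,\lambda_i$, and we set $n:=y/|y|$ and $\tau:=n^\perp$.

\section{Known estimates for the Ginzburg-Landau energy}\label{sec:known}

For $\omega\subset\R^2$ open and $W\in H^1(\omega;\C)$, let $JW:=\det\nabla W$ and
\[
F_\ell(W;\omega):=\int_\omega\frac12|\nabla W|^2+\frac1{4\ell^2}(1-|W|^2)^2 .
\]
The norm of $W^{-1,1}(\omega)$ is defined with Lipschitz test functions vanishing on $\partial\omega$.

The degree one solution $f(r)e^{\ii\theta}$ of $-\Delta W=(1-|W|^2)W$ has an increasing profile, with $f(r)\le Cr$ and $0\le1-f(r)^2\le C/(1+r^2)$, see \cite{HH}. It is locally minimizing \cite{Mi}, and the constant of \cite{BBH} is
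\begin{equation}\label{gamma}
\gamma=\lim_{R\to\infty}\big[F_1(fe^{\ii\theta};B_R)-\pi\log R\big].
\end{equation}

The next lemma lists the three results on vortices that we take from the literature.

\begin{lem}\label{lem:known}
{\rm(a)} Let $d=\pm1$. If $\|JW_\ell-\pi d\delta_0\|_{W^{-1,1}(B_1)}\to0$ along a sequence $\ell\to0$, then
\[
\liminf\big[F_\ell(W_\ell;B_1)-\pi\log(1/\ell)\big]\ge\gamma .
\]

{\rm(b)} Let $\omega=B_4\setminus\bar B_1$ and $M>0$. There is $C_M$ such that, for $\ell$ small enough, $F_\ell(W;\omega)\le M$ implies $\|JW\|_{W^{-1,1}(\omega)}\le C_M\ell$.

{\rm(c)} Let $\omega$ be bounded, let $\rho$ be Lipschitz and bounded below by a positive constant, and let $a_1,\dots,a_N\in\omega$ be at distance at least $r_0$ from each other and from $\partial\omega$. Suppose that $d_i=\pm1$ and
\begin{gather*}
\int_\omega\frac\rho2|\nabla W|^2+\frac{\rho^2}{2\eps^2}(1-|W|^2)^2\le\pi\logeps\sum_i\rho(a_i)+M,\\
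\Big\|JW-\pi\sum_id_i\delta_{a_i}\Big\|_{W^{-1,1}(\omega)}\le\eps^{1/3}.
\end{gather*}
Then, for $\eps$ small enough, there are points $\hat a_i\in B(a_i,2\eps^{1/3})$ with
\[
\Big\|JW-\pi\sum_id_i\delta_{\hat a_i}\Big\|_{W^{-1,1}(\omega)}\le\eps\logeps^{C}.
\]
The exponent $C$ and the threshold for $\eps$ depend only on $N$, $r_0$, $M$ and the bounds on $\rho$.
\end{lem}

For (a) see \cite{AP} or \cite{JSp1}. Statement (b) is a case of \cite[Theorem 1.1]{JSp1}. Statement (c) is \cite[Proposition 2]{JS}, applied with weight $\eta^2=\rho$ and parameter $\eps/\sqrt2$.

\section{Some properties of the acoustic field}\label{sec:acoustic}

System \eqref{AC} has smooth coefficients and is symmetrized by $\operatorname{diag}(1,\rho,\rho)$. Its Cauchy problem, with or without a source, is therefore well posed in $H^s(\T^2)$ for every real $s$. In particular $(\sigma,v)$ is well defined. We write $g_i(t):=\nabla\log\rho(a_i(t),t)$.

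\begin{prop}\label{prop:reg}
The fields $\sigma$ and $u:=v-K$ belong to $C([0,T];H^{3/4})$, and $\curl v=2\pi\sum_id_i\delta_{a_i(t)}$.
\end{prop}

\begin{proof}
Since $DU$ is symmetric, \eqref{AC} implies $\partial_t\curl v+\dv(U\curl v)=0$. This gives the last assertion.

Near the $i$th trajectory, call a function \emph{tame} if it is a finite sum of products $b(y,t)h(y)$, where $b$ is smooth and $h$ is either $\log|y|$ or is smooth off the origin and homogeneous of degree zero. Tame functions are continuous in time with values in $W^{1,8/5}_{\rm loc}\subset H^{3/4}_{\rm loc}$. In the variables $(y,t)$ we have $D_t=\partial_t+(U-\dot a_i)\cdot\nabla_y$, and $U-\dot a_i$ vanishes at $y=0$. Hence $D_t$ preserves tameness, and $D_t\arg y$ is tame. Set
\[
\Theta:=d\Big(\arg y+\tfrac12(g_i^\perp\cdot y)\log|y|\Big),\qquad \sigma^\flat:=-D_t\Theta,\qquad v^\flat:=\nabla\Theta .
\]
Then $\sigma^\flat$ and $v^\flat-d\,y^\perp/|y|^2$ are tame. For $y\ne0$ the pair $(\sigma^\flat,v^\flat)$ solves the second equation in \eqref{AC}. It solves the first one up to a tame source, because
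\[
\dv(\rho v^\flat)=d\rho\,(\nabla\log\rho-g_i)\cdot\frac{y^\perp}{|y|^2}+\frac d2\nabla\rho\cdot\nabla\big[(g_i^\perp\cdot y)\log|y|\big].
\]
The flux densities of the two equations across the tube $|y|=r$ are
\[
\sigma^\flat(U-\dot a_i)\cdot n+\rho v^\flat\cdot n\qquad\text{and}\qquad v^\flat\,(U-\dot a_i)\cdot n+\sigma^\flat n .
\]
Both are $O(|\log r|)$, so the equations hold across $y=0$ in the sense of distributions.

Multiply $(\sigma^\flat,v^\flat)$ by $\chi_{r_0}(y_i)$, sum over $i$, and subtract the result from $(\sigma,v)$. By \eqref{admissible}, the difference solves \eqref{AC} with data in $H^{3/4}$ and a source in $C([0,T];H^{3/4})$. It therefore belongs to $C([0,T];H^{3/4})$.
\end{proof}

\begin{rem}{\rm
At a time when $v-v^\flat$ is continuous at $a_i$, the law \eqref{law} takes the form
\[
\bar v_i^\eps=(v-v^\flat)(a_i)-\frac{d_i}2\Big(\log\frac{\sqrt{2\rho_i}}{\eps}+\frac\gamma\pi-\frac12\Big)\nabla^\perp\log\rho(a_i)+o(1).
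\]
We will not need this additional regularity.}
\end{rem}

We record some consequences of Proposition \ref{prop:reg}. By the embedding $H^{3/4}\subset L^8$ and the rescaled trace inequality, for $r\le r_0$,
\begin{equation}\label{trace}
\int_{\partial B(a_i,r)}|u|^2+\sigma^2\le Cr^{1/2},\qquad
\int_{\partial B(a_i,r)}|u|+|\sigma|\le Cr^{3/4}.
\end{equation}
Let $\beta:=(1+|u|)/|y|+|u|^2+\sigma^2$. H\"older's inequality and \eqref{trace} give
\begin{equation}\label{beta}
\int_{B(a_i,r)}\beta+\frac{|\sigma|}{|y|}\le Cr^{3/4},\qquad \int_{\partial B(a_i,r)}\beta\le Cr^{-1/4}.
\end{equation}
On $B(a_i,r_0)$ we have $v=d\tau/|y|+u$. For smooth $A$ it follows that
\[
q_*[A]=\frac{\rho_i}{2|y|^2}A(a_i)\tau\cdot\tau+O(\beta),
\]
and hence, for $0<r<r'\le r_0$,
\begin{equation}\label{annulus}
\int_{r<|y|<r'}q_*[A]=\frac\pi2\rho_i\tr A(a_i)\log\frac{r'}r+O(r'^{3/4}).
\end{equation}
In particular,
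\begin{equation}\label{estar}
\int_{\Omega_\eps(t)}e_*=\pi\logeps\sum_i\rho_i(t)+O(1).
\end{equation}

\begin{prop}\label{prop:balance}
Uniformly for $t\in[0,T]$,
\begin{equation}\label{balE}
\Big[\int_{\Omega_\eps}e_*\Big]_0^t=-\int_0^t\!\!\int_{\Omega_\eps}q_*[A_U]+O(\eps^{1/2}).
\end{equation}
If $\varphi$ is smooth, $D_t\varphi=0$ and $X=X_\varphi$, then
\begin{equation}\label{balP}
\Big[\int_{\T^2}\sigma v\cdot X\Big]_0^t=\int_0^t\!\!\int_{\Omega_\eps}q_*[A_X]+2\pi\sum_id_i\int_0^t\nabla\varphi(a_i)\cdot\bar v_i^\eps+O(\eps^{1/2}).
\end{equation}
\end{prop}

\begin{proof}
{\bf 1}. Away from the trajectories, $(\sigma,v)$ is in $C_tH^{3/4}_{\rm loc}\cap C^1_tH^{-1/4}_{\rm loc}$. In this class the Leibniz rule holds for quadratic expressions, and traces on circles depend continuously on the circle and on time. This justifies the computations below.

From \eqref{euler} and \eqref{AC},
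\begin{equation}\label{locE}
\partial_te_*+\dv(e_*U+\rho\sigma v)=-q_*[A_U].
\end{equation}
If $D_t\varphi=0$, then $D_tX=X\cdot\nabla U$, and so $D_t(v\cdot X)=-X\cdot\nabla\sigma$. Using also $\curl v=0$ and $\dv(\rho X)=0$, we find
\begin{equation}\label{locP}
\partial_t(\sigma v\cdot X)+\dv\Big[(v\cdot X)(\sigma U+\rho v)+\tfrac12(\sigma^2-\rho|v|^2)X\Big]=q_*[A_X].
\end{equation}
We integrate these identities over $\Omega_\eps(t)$. Since $\dot\rho_i=-\rho_i\dv U(a_i)$, we have $\dot\lambda=\frac12\lambda\dv U(a_i)$. The normal velocity of $U$ relative to the moving circle $\Gamma:=\partial B(a_i,\lambda)$ is thus
\[
\nu:=(U-\dot a_i)\cdot n-\dot\lambda=\lambda\Big(n\cdot DU(a_i)n-\tfrac12\dv U(a_i)\Big)+O(\lambda^2),
\]
and its leading term has mean zero on $\Gamma$.

{\bf 2}. The boundary term produced by \eqref{locE} is $\int_\Gamma e_*\nu+\rho\sigma\,v\cdot n$. On $\Gamma$ we have $e_*=\rho_i/(2\lambda^2)+O(\beta)$ and $v\cdot n=u\cdot n$. By \eqref{trace} and \eqref{beta}, this term is $O(\lambda^{1/2})$. This proves \eqref{balE}.

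{\bf 3}. With $Y:=\rho X=\nabla^\perp\varphi$, the boundary term produced by \eqref{locP} is
\[
\int_\Gamma\sigma(v\cdot X)\nu+\tfrac12\sigma^2X\cdot n\ +\ \int_\Gamma(v\cdot n)(v\cdot Y)-\tfrac12|v|^2\,Y\cdot n .
\]
The first integral is $O(\lambda^{1/2})$. Inserting $v=d\tau/\lambda+u$ in the second, we obtain
\[
-\frac1{2\lambda^2}\int_\Gamma Y\cdot n+\frac d\lambda\int_\Gamma u^\perp\cdot Y+O(\lambda^{1/2}).
\]
The first term vanishes because $\dv Y=0$. The mean of $u$ over $\Gamma$ is $\bar v_i^\eps$, so the second equals $2\pi d\,\nabla\varphi(a_i)\cdot\bar v_i^\eps+O(\lambda^{3/4})$. Finally, $\int_{B(a_i,\lambda)}|\sigma||v|=O(\lambda^{3/4})$ by \eqref{beta}, and \eqref{balP} follows.
\end{proof}

\section{Transport and localization of the Jacobian}\label{sec:transport}

In this section we establish the exact form of \eqref{twoids} and draw its first consequences. We write $w$ for $w_\eps$, and set $E_\eps:=\int e_\eps$ and $Q:=\Delta\sqrt\rho/(2\sqrt\rho)$.

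\begin{lem}\label{lem:ids}
For every smooth solution of \eqref{GP} and every smooth $\varphi(x,t)$,
\begin{gather}
\partial_t\sigma_\eps+\dv(\sigma_\eps U+\rho j_\eps)=0,\label{idmass}\\
\big\|\partial_tj_\eps+U\cdot\nabla j_\eps+j_\eps\cdot\nabla U+\nabla\sigma_\eps\big\|_{H^{-5}}\le C\eps(1+E_\eps),\label{idcurrent}\\
\frac d{dt}\Big(E_\eps-\eps\int Q\sigma_\eps\Big)=-\int q_\eps[A_U]-\eps\int\sigma_\eps D_tQ,\label{idenergy}\\
\frac2\eps\frac d{dt}\int\varphi J_\eps=\frac2\eps\int(D_t\varphi)J_\eps-\int q_\eps[A_{X_\varphi}]-\eps\int\sigma_\eps X_\varphi\cdot\nabla Q .\label{idjac}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{euler}, equation \eqref{GP} is equivalent to
\begin{equation}\label{weq}
\ii\rho D_tw=\frac\eps2\,\cN-\eps\rho Qw,\qquad \cN:=-\dv(\rho\nabla w)+\frac2\eps\rho\sigma_\eps w .
\end{equation}
Here $\sigma_\eps=\rho(|w|^2-1)/\eps$, and $\cN$ is the $L^2$ gradient of $E_\eps$ with respect to $w$. Taking the product of \eqref{weq} with $\ii w$ gives \eqref{idmass}.

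For any vector field $X$, integration by parts gives
\begin{equation}\label{inner}
\int(\cN,X\cdot\nabla w)=\int\rho\sum_{k,m}\partial_kX_m(\partial_kw,\partial_mw)-\dv(\rho X)\frac{|\nabla w|^2}2-\dv(\rho^2X)\frac{\sigma_\eps^2}{2\rho^2}.
\end{equation}
When $\dv(\rho X)=0$ we have $\dv(\rho^2X)=-\rho^2\dv X$, and the right-hand side equals $\int q_\eps[A_X]$.

Next,
\[
\frac{dE_\eps}{dt}=\int\partial_t\rho\,\frac{|\nabla w|^2}2+\partial_t(\rho^2)\frac{\sigma_\eps^2}{2\rho^2}-(\cN,U\cdot\nabla w)+(\cN,D_tw).
\]
By \eqref{inner} and $\partial_t(\rho^2)+\dv(\rho^2U)=-\rho^2\dv U$, the first three terms add up to $-\int q_\eps[A_U]$. By \eqref{weq}, $(\cN,D_tw)=\eps Q\rho D_t(\sigma_\eps/\rho)$. This proves \eqref{idenergy}.

Differentiating the definition of $j_\eps$ and using the symmetry of $DU$, we get
\begin{equation}\label{jeq}
D_tj_\eps+j_\eps\cdot\nabla U=2(\ii D_tw,\nabla w)+\nabla(\ii w,D_tw).
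\end{equation}
By \eqref{weq},
\begin{align*}
2(\ii D_tw,\nabla w)&=\frac\eps\rho(\cN,\nabla w)-\eps Q\nabla|w|^2,\\
(\ii w,D_tw)+\sigma_\eps&=\eps\Big[\frac1{4\rho}\dv(\rho\nabla|w|^2)-\frac12|\nabla w|^2-\frac{\sigma_\eps^2}\rho+Q|w|^2\Big].
\end{align*}
Test \eqref{jeq} against $Y\in H^5\subset C^3$ and use \eqref{inner} with $X=Y/\rho$. This gives \eqref{idcurrent}. Finally, half the curl of \eqref{jeq} reads $\partial_tJ_\eps+\dv(J_\eps U)=\curl(\ii D_tw,\nabla w)$. Testing against $\varphi$ and using \eqref{inner} with $X=X_\varphi$, we obtain \eqref{idjac}.
\end{proof}

From now until the end of Section \ref{sec:law} we assume the hypotheses of Theorem \ref{thm:energy}. By \eqref{estar}, $E_\eps(0)\le C\logeps$. Since $|q_\eps[A]|\le|A|e_\eps$, where $|A|$ is the operator norm, \eqref{idenergy} and Gronwall's lemma give
\begin{equation}\label{crude}
E_\eps(t)\le C\logeps\qquad\text{on }[0,T].
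\end{equation}
All the terms containing $Q$ in Lemma \ref{lem:ids} are therefore $o(1)$. Moreover, by \eqref{idmass} and \eqref{idcurrent}, $(\sigma_\eps,j_\eps)$ solves \eqref{AC} with a source of size $O(\eps\logeps)$ in $H^{-5}$. With \eqref{H1}, this yields
\begin{equation}\label{weakconv}
\sup_{t\in[0,T]}\big\|(\sigma_\eps,j_\eps)-(\sigma,v)\big\|_{H^{-5}}\to0 .
\end{equation}

\begin{prop}\label{prop:loc}
Let $M>0$. For $\eps$ small enough, at every time $t$ with $\Sigma_\eps(t)\le M$,
\begin{equation}\label{loc}
\Big|\int\zeta J_\eps-\pi d_i\zeta(a_i)\Big|\le\eps^{3/4}\|\nabla\zeta\|_\infty
\end{equation}
for all $i$ and all Lipschitz functions $\zeta$ vanishing outside $B(a_i,r_0)$.
\end{prop}

\begin{proof}
Put $\mu:=J_\eps(t)-\pi\sum_id_i\delta_{a_i(t)}$. Given a smooth $\zeta$, apply \eqref{idjac} to the solution of $D_t\varphi=0$ with $\varphi(\cdot,t)=\zeta$. By \eqref{H1} and \eqref{crude},
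\begin{equation}\label{C2}
|\langle\mu,\zeta\rangle|\le C\eps^{4/5}\|\zeta\|_{C^2}.
\end{equation}
The total variation of $\mu$ is $O(\logeps)$. Mollifying a Lipschitz test function at scale $\eps^{2/5}$, we deduce that $\|\mu\|_{W^{-1,1}}\le C\eps^{2/5}\logeps\le\eps^{1/3}$.

Let $\omega$ be the union of the discs $B(a_i,r_0)$, lifted to the plane. By \eqref{estar} and the bound $\Sigma_\eps(t)\le M$, Lemma \ref{lem:known}(c) applies in $\omega$ and provides points $\hat a_i$. Taking for $\zeta$ in \eqref{C2} the components of $\chi_{r_0/2}(y_i)\,y_i$, we find $|\hat a_i-a_i|\le C\eps^{4/5}$. Hence $\|\mu\|_{W^{-1,1}(\omega)}\le C\eps^{4/5}$, which implies \eqref{loc}.
\end{proof}

\section{Energy and stress near the cores}\label{sec:core}

The estimates of this section hold at a fixed time.

\begin{prop}\label{prop:core}
Let $M>0$. Uniformly over the times at which $\Sigma_\eps(t)\le M$,
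\begin{equation}\label{coerc}
\cD_\eps\le\Sigma_\eps+o(1).
\end{equation}
If $A$ is a smooth field of symmetric matrices on $\T^2\times[0,T]$ with $A(a_i(t),t)=\alpha_i(t)I$ for all $i$ and $t$, then at those times
\begin{equation}\label{conformal}
|\cR_\eps[A]|\le\|A\|_\infty\,\Sigma_\eps+o(1).
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1: the inner discs.} Define
\[
\Delta_i:=\int_{B(a_i,\sqrt\eps)}e_\eps-\pi\rho_i\log\frac{\sqrt\eps}{\lambda_i}.
\]
On $B(a_i,\sqrt\eps)$ we may freeze $\rho$ and $A$ at $a_i$, at a total cost $O(\sqrt\eps\logeps)$ by \eqref{crude}. Therefore
\[
\Delta_i=\rho_i\Big[F_{\ell_i}\big(w;B(a_i,\sqrt\eps)\big)-\pi\log\frac{\sqrt\eps}{\ell_i}-\gamma\Big]+o(1).
\]
Rescale the disc to $B_1$. The parameter becomes $\ell_i/\sqrt\eps$, and by \eqref{loc} the Jacobian is within $\eps^{1/4}$ of $\pi d_i\delta_0$. Lemma \ref{lem:known}(a), applied along an arbitrary sequence of values of $(\eps,t)$, shows that
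\begin{equation}\label{Deltapos}
\Delta_i\ge-o(1).
\end{equation}
By \eqref{annulus}, the contribution of $B(a_i,\sqrt\eps)$ to $\cR_\eps[A]$ is $\alpha_i\Delta_i+o(1)$.

{\bf Step 2: the outer region.} Let $p:=j_\eps/|w|$, and set $\eta:=p-v$ and $s:=\sigma_\eps-\sigma$ on $O_\eps$, both extended by zero. Almost everywhere,
\[
(\partial_kw,\partial_mw)=\partial_k|w|\,\partial_m|w|+p_kp_m .
\]
On $O_\eps$ we thus have
\begin{equation}\label{split}
q_\eps[A]=q_*[A]+\rho Av\cdot\eta+\frac{\tr A}2\sigma s+q'[A],
\end{equation}
where
\[
q'[A]:=\frac\rho2\big(A\nabla|w|\cdot\nabla|w|+A\eta\cdot\eta\big)+\frac{\tr A}4s^2 .
\]
Note that $|q'[A]|\le|A|\,q'[I]$ and $\int_{O_\eps}q'[I]=\cD_\eps$.

Since $|j_\eps-p|\le\big|1-|w|^2\big|\,|\nabla w|\le C\eps e_\eps$, we have
\begin{equation}\label{jp}
\|j_\eps-p\|_{L^1}\le C\eps\logeps .
\end{equation}
The $L^1$ norms of $p,v,\sigma_\eps,\sigma$ on the inner discs are $o(1)$. Together with \eqref{weakconv}, these facts show that
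\begin{equation}\label{weaketa}
\|(\eta,s)\|_{H^{-5}}=o(1).
\end{equation}

{\bf Step 3: the singular part of the linear term.} Because $A(a_i)=\alpha_iI$, Proposition \ref{prop:reg} allows us to write
\[
\rho Av=\sum_i\alpha_i\rho_id_i\,\mathbf 1_{B(a_i,r_0)}\frac{y_i^\perp}{|y_i|^2}+Z,\qquad Z\in C([0,T];L^2),
\]
with $Z$ independent of $\eps$. Let $h:=\log\big(r_0/\max(|y|,\sqrt\eps)\big)$ on $B(a_i,r_0)$, extended by zero. Then $\nabla^\perp h=-y^\perp/|y|^2$ on the annulus $\sqrt\eps<|y|<r_0$, and $\nabla h=0$ elsewhere. By \eqref{loc},
\[
\int_{\sqrt\eps<|y|<r_0}\frac{y^\perp}{|y|^2}\cdot(j_\eps-v)=2\Big(\int hJ_\eps-\pi d\,h(a_i)\Big)=O(\eps^{1/4}).
\]
By \eqref{jp}, replacing $j_\eps$ with $p$ changes the left-hand side by $O(\sqrt\eps\logeps)$. Combining this with Step 1 and \eqref{split}, we reach
\begin{equation}\label{master}
\cR_\eps[A]=\sum_i\alpha_i\Delta_i+\int_{O_\eps}q'[A]+\int\Big(Z\cdot\eta+\frac{\tr A}2\sigma s\Big)+o(1).
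\end{equation}

{\bf Step 4: conclusion.} Take first $A=I$. From \eqref{master} and \eqref{Deltapos} we get $\cD_\eps\le M+C\sqrt{\cD_\eps}+o(1)$, so $(\eta,s)$ is bounded in $L^2$. For any $A$ as in the statement, the pairs $(Z,\sigma\tr A)(t)$ form a compact subset of $L^2$. By \eqref{weaketa}, the last integral in \eqref{master} is then $o(1)$. For $A=I$ this gives
\[
\Sigma_\eps=\sum_i|\Delta_i|+\cD_\eps+o(1),
\]
which implies \eqref{coerc}. Inserting this relation in \eqref{master} gives \eqref{conformal}.
\end{proof}

We next show that the Jacobian is small against functions vanishing to second order at a vortex.

\begin{lem}\label{lem:quad}
Let $M>0$ and $0<R\le r_0/8$. Suppose that $\zeta\in C^1$ is supported in $B(a_i,2R)$, that $\zeta(a_i)=0$, and that $|\nabla\zeta|\le L|y_i|$. If $\Sigma_\eps(t)\le M$ and $\eps$ is small enough, then
\[
\frac1\eps\Big|\int\zeta J_\eps\Big|\le C_ML\,(R+\eps^{1/4}),
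\]
with $C_M$ independent of $R$.
\end{lem}

\begin{proof}
Let $r_k:=2^{k-1}\sqrt\eps$ for $k\geq1$. Write $\zeta=\sum_{k\ge0}\zeta_k$, with $\zeta_0:=\chi_{r_1}(y)\zeta$ and $\zeta_k:=(\chi_{r_{k+1}}-\chi_{r_k})(y)\zeta$. Since $\|\nabla\zeta_0\|_\infty\le CL\sqrt\eps$, estimate \eqref{loc} gives $|\int\zeta_0J_\eps|\le CL\eps^{5/4}$.

For $k\ge1$, the function $\zeta_k$ vanishes unless $r_k<2R$. It is supported in the annulus $r_k\le|y|\le4r_k$, and $\|\nabla\zeta_k\|_\infty\le CLr_k$. On this annulus $e_\eps\le2e_*+2q'[I]$. By \eqref{annulus} and \eqref{coerc}, the energy of the annulus is thus bounded by a constant independent of $k$ and $\eps$. Rescaling by $r_k$ and applying Lemma \ref{lem:known}(b) with $\ell=\eps/r_k\le\sqrt\eps$, we get
\[
\Big|\int\zeta_kJ_\eps\Big|\le C_M\,\eps\,\|\nabla\zeta_k\|_\infty\le C_ML\,\eps\,r_k .
\]
Summing the geometric series completes the proof.
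\end{proof}

\section{Control of the stress in time average}\label{sec:average}

We now remove the restriction on $A$ in \eqref{conformal}. This is the central estimate of the paper.

\begin{prop}\label{prop:average}
There is a constant $C_1$, depending only on $\rho$, with the following property. Let $M>0$, and suppose that $\Sigma_\eps\le M$ on an interval $[0,T_\eps]\subset[0,T]$. For every smooth vector field $X$ on $\T^2\times[0,T]$, uniformly for $t\le T_\eps$,
\[
\Big|\int_0^t\cR_\eps[A_X]\Big|\le C_1\|DX\|_\infty\int_0^t\Sigma_\eps+o(1).
\]
\end{prop}

\begin{proof}
{\bf 1}. Let $B_i(t)$ be the traceless symmetric part of $DX(a_i(t),t)$. For $0<R\le r_0/8$, define
\[
\varphi:=\sum_i\chi_R(y_i)\,\frac{\rho_i}2\,y_i^\perp\cdot B_iy_i,\qquad Y:=X_\varphi .
\]
Since $\nabla^\perp(\frac12y^\perp\cdot B_iy)=B_iy$, we have $DY(a_i)=B_i$. Hence $A_{X-Y}$ is a multiple of the identity at each $a_i(t)$. Furthermore $\|A_{X-Y}\|_\infty\le C_1\|DX\|_\infty$, with $C_1$ independent of $R$. By \eqref{conformal} and $\Sigma_\eps\ge-o(1)$, for fixed $R$,
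\begin{equation}\label{av1}
\Big|\int_0^t\cR_\eps[A_{X-Y}]\Big|\le C_1\|DX\|_\infty\int_0^t\Sigma_\eps+o(1).
\end{equation}
It remains to estimate the two parts of $\cR_\eps[A_Y]$. In what follows, constants may depend on $X$ and $M$, but not on $R$.

{\bf 2}. The functions $\varphi$ and $D_t\varphi$ vanish at the $a_i$ and are supported in the discs $B(a_i,2R)$. Since $|D^2\varphi|\le C$ and $|U-\dot a_i|\le C|y_i|$, they satisfy $|\nabla\varphi|+|\nabla D_t\varphi|\le C|y_i|$ on these discs. Integrating \eqref{idjac} and applying Lemma \ref{lem:quad}, we obtain
\begin{equation}\label{av2}
\Big|\int_0^t\!\!\int q_\eps[A_Y]\Big|\le\frac2\eps\Big|\Big[\int\varphi J_\eps\Big]_0^t\Big|+\frac2\eps\int_0^t\Big|\int(D_t\varphi)J_\eps\Big|+o(1)\le CR+o(1).
\end{equation}

{\bf 3}. Set $\tilde Y:=\nabla^\perp\varphi$. On $B(a_i,2R)$ we have $\rho DY=D\tilde Y+O(|y|)$, and therefore
\[
q_*[A_Y]=\frac{\tau\cdot D\tilde Y\tau}{|y|^2}+O(\beta).
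\]
In polar coordinates $r\,\tau\cdot D\tilde Y\tau=\partial_\theta(\tilde Y\cdot\tau)+\tilde Y\cdot n$. The integral of this expression over any circle centred at $a_i$ vanishes, because $\dv\tilde Y=0$. By \eqref{beta},
\begin{equation}\label{av3}
\Big|\int_{\Omega_\eps}q_*[A_Y]\Big|\le CR^{3/4}.
\end{equation}

{\bf 4}. Adding \eqref{av1}, \eqref{av2} and \eqref{av3}, we find
\[
\limsup_{\eps\to0}\ \sup_{t\le T_\eps}\Big(\Big|\int_0^t\cR_\eps[A_X]\Big|-C_1\|DX\|_\infty\int_0^t\Sigma_\eps\Big)\le CR^{3/4}.
\]
The left-hand side does not depend on $R$, so we may let $R\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:energy}}

Estimate \eqref{coerc} at $t=0$ shows that $\Sigma^0\ge0$. Let $C_0:=C_1\|DU\|_\infty$ and $M:=e^{C_0T}\Sigma^0+1$. For small $\eps$ we have $\Sigma_\eps(0)<M$. Let $T_\eps$ be the largest time in $[0,T]$ such that $\Sigma_\eps\le M$ on $[0,T_\eps]$.

Subtracting \eqref{balE} from the integral of \eqref{idenergy}, we get
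\[
\Sigma_\eps(t)=\Sigma_\eps(0)-\int_0^t\cR_\eps[A_U]+o(1).
\]
For $t\le T_\eps$, Proposition \ref{prop:average} then yields
\[
\Sigma_\eps(t)\le\Sigma^0+C_0\int_0^t\Sigma_\eps+o(1).
\]
By Gronwall's lemma, $\Sigma_\eps(t)\le e^{C_0t}\Sigma^0+o(1)$ on $[0,T_\eps]$. In particular $\Sigma_\eps(T_\eps)<M$ for small $\eps$. Since $\Sigma_\eps$ is continuous, this forces $T_\eps=T$. The bound on $\cD_\eps$ is \eqref{coerc}. \qed

\section{Proof of Theorem \ref{thm:law}}\label{sec:law}

By \eqref{H2} and Theorem \ref{thm:energy}, $\Sigma_\eps\to0$ uniformly on $[0,T]$. Proposition \ref{prop:average} therefore gives
\begin{equation}\label{Rzero}
\int_0^t\cR_\eps[A_X]=o(1)\qquad\text{for every smooth }X.
\end{equation}

{\bf 1}. By \eqref{trace}, $\bar v_i^\eps$ is a continuous function of size $O(\eps^{-1/4})$. Hence $|\xi_i^\eps-a_i|\le C\eps^{3/4}$. If $\varphi$ is smooth and $D_t\varphi=0$, then \eqref{law} implies
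\begin{equation}\label{phixi}
\Big[\varphi(\xi_i^\eps,\cdot)\Big]_0^t=\eps\int_0^t\nabla\varphi(\xi_i^\eps)\cdot\bar v_i^\eps=\eps\int_0^t\nabla\varphi(a_i)\cdot\bar v_i^\eps+O(\eps^{3/2}).
\end{equation}

{\bf 2}. Consider the remainder
\[
G_\eps(t):=\frac2\eps\Big(J_\eps-\pi\sum_id_i\delta_{\xi_i^\eps}\Big)-\curl\Big(\frac{\sigma v}\rho\Big).
\]
With $\varphi$ as above and $X=X_\varphi$, we have
\[
\langle G_\eps,\varphi\rangle=\frac2\eps\int\varphi J_\eps-\frac{2\pi}\eps\sum_id_i\varphi(\xi_i^\eps)+\int\sigma v\cdot X .
\]
The increments of the three terms are given by \eqref{idjac}, \eqref{phixi} and \eqref{balP}. The contributions of $\bar v_i^\eps$ cancel, and by \eqref{Rzero},
\[
\Big[\langle G_\eps,\varphi\rangle\Big]_0^t=-\int_0^t\cR_\eps[A_X]+o(1)=o(1).
\]
By hypothesis $G_\eps(0)\to0$. Let $\Phi_t$ be the flow of $U$. We have shown that $\langle G_\eps(t),\varphi^0\circ\Phi_t^{-1}\rangle\to0$ uniformly in $t$, for every smooth $\varphi^0$. Along any sequence of values of $(\eps,t)$ with $\eps\to0$, the Banach-Steinhaus theorem makes this convergence uniform for $\varphi^0$ in bounded subsets of $C^\infty(\T^2)$. Taking $\varphi^0=\zeta\circ\Phi_t$ for a fixed smooth $\zeta$, we obtain \eqref{expansion}.

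{\bf 3}. Fix $i$ and $P^0\in\R^2$. Let $\varphi$ solve $D_t\varphi=0$ with initial value $\chi_{r_0}(y_i)\,P^0\cdot y_i$. It vanishes near the other trajectories. The vector $P(t):=\nabla\varphi(a_i(t),t)$ solves $\dot P=-DU(a_i)^TP$, and $X=X_\varphi$ satisfies $\rho_i\dv X(a_i)=P\cdot g_i^\perp$. By \eqref{annulus} and the Cauchy criterion,
\[
\int_{\Omega_\eps}q_*[A_X]-\pi\logeps\,P\cdot g_i^\perp
\]
converges uniformly in $t$ as $\eps\to0$. Then \eqref{balP} gives
\[
\int_0^tP\cdot\bar v_i^\eps=-\frac{d_i}2\logeps\int_0^tP\cdot g_i^\perp+k(t)+o(1),
\]
where $k$ is continuous, independent of $\eps$, and linear in $P^0$. The first term on the right equals $\logeps\,P(t)\cdot b_i(t)$. The left-hand side of \eqref{phixi} is $P\cdot(\xi_i^\eps-a_i)+O(\eps^{3/2})$. Thus
\[
P\cdot(\xi_i^\eps-a_i)=\eps\logeps\,P\cdot b_i+\eps k+o(\eps).
\]
Since $P^0\mapsto P(t)$ is invertible, \eqref{xiexp} follows. \qed

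\section{Construction of initial data}\label{sec:data}

On the torus, the circulations of $v^0$ must be quantized. This is the only restriction that we add to \eqref{admissible}.

\begin{prop}\label{prop:data}
Assume \eqref{admissible}, and suppose that $v^0=(\ii w^0,\nabla w^0)$ for some $w^0\in W^{1,1}(\T^2;S^1)$. Then there are smooth initial data satisfying all the hypotheses of Theorem \ref{thm:law}.
\end{prop}

For instance, $\sigma^0$ may be any function in $H^{3/4}$, and $w^0$ any map that is smooth away from the $a_i^0$ and equals $(y_i/|y_i|)^{d_i}$ near them, in complex notation. One may further multiply $w^0$ by $e^{\ii\phi}$ with $\phi\in H^{7/4}$ real.

\begin{proof}
All quantities are taken at $t=0$. Mollify $\sigma^0$ at scale $\sqrt\eps$, multiply by $1-\sum_i\chi_{\sqrt\eps}(y_i)$, and call the result $\sigma^\sharp$. Then
\[
\sigma^\sharp\to\sigma^0\ \text{ in }L^8,\qquad \|\sigma^\sharp\|_\infty\le C\eps^{-1/8},\qquad \|\nabla\sigma^\sharp\|_{L^2}\le C\eps^{-1/2}.
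\]
Define $w_\eps:=m\,w^0\in H^1$, where
\[
m:=\frac{f(|y_i|/\ell_i)}{f(\sqrt\eps/\ell_i)}\ \text{ on }B(a_i,\sqrt\eps),\qquad
m:=\Big(1+\frac{\eps\sigma^\sharp}{\rho}\Big)^{1/2}\ \text{ on }O_\eps .
\]

On $O_\eps$ we have $e_\eps=\frac\rho2m^2|v^0|^2+\frac\rho2|\nabla m|^2+\frac12(\sigma^\sharp)^2$, which differs from $e_*$ by $o(1)$ in $L^1$. On the inner discs, we use $f(\sqrt\eps/\ell_i)=1+O(\eps)$, \eqref{gamma} and \eqref{beta} to find
\[
\int_{B(a_i,\sqrt\eps)}e_\eps=\pi\rho_i\log\frac{\sqrt\eps}{\lambda_i}+o(1).
\]
With \eqref{annulus}, this proves \eqref{H2}.

On the inner discs, $0\le1-m^2\le C\eps^2/(\eps^2+|y|^2)$. It follows that $\sigma_\eps\to\sigma^0$ in $L^1$, and that $\|(m^2-1)v^0\|_{L^1}\le C\eps$. Since
\[
j_\eps=m^2v^0,\qquad J_\eps-\pi\sum_id_i\delta_{a_i}=\tfrac12\curl\big((m^2-1)v^0\big),
\]
we obtain \eqref{H1}, with $C\eps$ in place of $\eps^{4/5}$.

For \eqref{expansion}, we must check that $\eps^{-1}(m^2-1)v^0\to\sigma^0v^0/\rho$ in distributions. The part carried by $O_\eps$ converges to this limit in $L^1$. On an inner disc, $(m^2-1)y^\perp/|y|^2$ has integral zero by symmetry. Hence, for a smooth vector field $Y$,
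\[
\Big|\int_{B(a_i,\sqrt\eps)}(m^2-1)\,v^0\cdot Y\Big|\le C\int_{B(a_i,\sqrt\eps)}(1-m^2)(1+|u|)\le C\eps^{7/4}.
\]

Finally, replace $w_\eps$ by a smooth map at distance at most $\eps^{10}$ in $H^1$. This affects none of the conclusions, and we take $\psi_\eps(0)=\sqrt\rho\,e^{\ii S/\eps}w_\eps$.
\end{proof}

\end{document}
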